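\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\sC}{\mathsf C}
\newcommand{\sR}{\mathsf R}
\newcommand{\sM}{\mathsf M}
\newcommand{\sE}{\mathsf E}
\newcommand{\sB}{\mathsf B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\bG}{\bar G}
\newcommand{\Sl}{\Sigma_{\rm loc}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{\bfseries The split-step Fourier method on the kinetic time scale of wave turbulence}
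\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine what the split-step Fourier method computes when it is run up to the kinetic time for the weakly nonlinear cubic Schr\"odinger equation, with random data on a large periodic box in dimension $d\ge2$. The time step $\tau$ is fixed and no CFL condition is imposed. The numerical spectrum converges to the solution of a wave kinetic equation in which frequencies are conserved modulo $2\pi/\tau$, on the whole lifespan of that solution. It follows that the Lie and Strang splittings approximate the usual wave kinetic equation to infinite order in $\tau$. The proof sums the Picard iterates by analytic continuation in the coupling constant.
\end{abstract}

\section{Introduction}

This work concerns long computations for the cubic Schr\"odinger equation
\begin{equation}\tag{NLS}\label{NLS}
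i\partial_tu+\Delta u=\eps|u|^2u
\end{equation}
on the torus $(\R/2\pi L\Z)^d$, $d\ge2$, with $L$ large, $\eps$ small and random initial data. Wave turbulence theory predicts that the spectrum $\E|\widehat u_k|^2$ evolves on the \emph{kinetic time} $\eps^{-2}$ and obeys the wave kinetic equation. After the equilibrium result of \textsc{Lukkarinen} and \textsc{Spohn} \cite{LS} and results on shorter times \cite{BGHS,CG}, this was proved for $d\ge3$ by \textsc{Deng} and \textsc{Hani}, first for small kinetic times \cite{DH1,DH2} and then on the whole lifespan of the kinetic solution \cite{DH3}.

\smallskip

In practice the theory is tested by integrating \eqref{NLS} numerically, see for instance \cite{BS}. With this purpose, \textsc{Chauleur} and \textsc{Mouzard} \cite{CM} discretized the Picard iterates of the equation and obtained schemes of high order in $\eps$ whose error is uniform in time. Their analysis builds on \textsc{Carles} and \textsc{Su} \cite{CS}, in a setting suggested by \textsc{Faou} and \textsc{Mouzard} \cite{FM}, and they conclude with a two-dimensional simulation up to time $\eps^{-2}$. Their estimates concern localized data on $\R^d$, which scatter. For turbulent data the norms involved diverge with $L$, and at the kinetic time the Picard iterates are no longer ordered by powers of $\eps$. Gronwall's lemma loses a factor $e^{c/\eps}$; see \cite{FW} for recent bounds on the growth of splitting errors on a torus. Normal form methods \cite{Faou} are designed for regimes where the actions are almost conserved. To our knowledge, no available result says what a time integrator computes in the turbulent regime.

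\smallskip

We answer this question for the standard split-step Fourier method. We do not compare numerical and exact trajectories. Instead we derive the kinetic limit of the scheme itself, with a fixed time step, for as long as the limit equation has a regular solution. The result includes dimension two, which is the one simulated in \cite{CM} and is not covered by \cite{DH1,DH2,DH3}. The limit equation differs from the usual one only by the resonances $\Omega\in\frac{2\pi}\tau\Z\setminus\{0\}$. Kinetic equations of this type have been derived formally for periodically driven systems \cite{GR,Hal}.

\smallskip

The proof borrows several ideas. The graphs are those of \textsc{Wyld} \cite{Wyld} and of \textsc{Martin}, \textsc{Siggia} and \textsc{Rose} \cite{MSR}. Estimating a graph by removing its vertices one at a time, and the cancellation in chains with small momentum transfer, come from \cite{DH1,DH2}. Summing melons and then ladders is familiar from random tensors \cite{GS}, and conformal maps are a classical way to sum a series outside its disc of convergence. We combine these so as to avoid the induction over time layers of \cite{DH3}. Once melons and ladders are summed, each graph is holomorphic in the coupling constant near the whole segment that joins $0$ to its actual value. A linear combination of about $(\log L)^2$ Picard iterates, all based at time zero, then approximates the numerical solution and its linearized flow.

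\smallskip

Section \ref{sec:main} states the main result and reduces it to a statement on graphs. Section \ref{sec:disp} gathers counting and dispersive estimates. The leading graphs are summed in Section \ref{sec:lead} and the others are bounded in Section \ref{sec:rest}. Section \ref{sec:conv} completes the proof, and Section \ref{sec:appl} draws the consequences for simulations.

\smallskip

Throughout, $L$ is large. The constants in $\lesssim$ do not depend on $L$. With $K$ the bandwidth of the scheme, $A\preceq B$ means $A\lesssim K^{C}B$ \emph{with an exponent $C$ that depends only on $d$}. Since $K$ will be a very small power of $L$, this notation absorbs logarithms and divisor bounds. A quantity is \emph{negligible} if it is $O(L^{-B})$ for every $B$.

\section{The scheme and main result}\label{sec:main}

\subsection{Split-step method and kinetic equation}

Let $KL$ be an even integer, $N=L^d$ and $\Lambda=L^{-1}\Z^d\cap[-K/2,K/2)^d$. Addition in $\Lambda$ is modulo $K\Z^d$, and $|k|$ is the length of the representative in $\Lambda$. Functions on the grid of mesh $2\pi/K$ are written $u(x)=N^{-1/2}\sum_{k\in\Lambda}\widehat u_ke^{ik\cdot x}$. The scheme is
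\begin{equation}\tag{SS}\label{SS}
u^{j+1}=e^{i\tau\Delta}\big(e^{-i\tau\eps|u^j|^2}u^j\big),\qquad \widehat u^{\,0}_k=\sqrt{n_0(k)}\,g_k,
\end{equation}
where the product is taken on the grid and the $g_k$ are independent standard complex Gaussians. Strang splitting is conjugate to \eqref{SS} by $e^{i\tau\Delta/2}$, so the process $(|\widehat u^j_k|)_{j,k}$ has the same law for both methods.

For $k_1=k+a$, $k_3=k+b$, $k_2=k+a+b$ in $\R^d$, let $\Omega=|k_1|^2-|k_2|^2+|k_3|^2-|k|^2=-2a\cdot b$ and
\[
Q(f_1,f_2,f_3)(k)=4\pi\sum_{m\in\Z}\int_{\R^{2d}}\boldsymbol\delta\Big(\Omega-\frac{2\pi m}\tau\Big)f_1(k_1)f_2(k_2)f_3(k_3)\,da\,db .
\]
The limit equation is
\begin{equation}\tag{WKE$_\tau$}\label{WKE}
\partial_tn=Q(n,n,n)+n\big(Q(n,1,n)-2Q(1,n,n)\big),\qquad n(0)=n_0 .
\end{equation}
The usual wave kinetic equation is obtained by keeping only $m=0$. We check in Section \ref{sec:kin} that \eqref{WKE} is locally well posed for the norm $\|\jb k^{d+1}n\|_\infty$. Its \emph{lifespan} is the maximal time of existence for this norm.

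\begin{theorem}\label{thm}
Let $d\ge2$ and $\frac9{10}\le\gamma<1$. There are $\kappa_0,c>0$, depending only on $d$ and $\gamma$, with the following property. Fix $\tau>0$, $0<\kappa\le\kappa_0$, a Schwartz function $n_0\ge0$, and any $T$ smaller than the lifespan of the solution $n$ of \eqref{WKE}. Let $\eps=L^{-\gamma}$ and $L^\kappa\le K\le2L^\kappa$. Then, for $L$ large enough,
\begin{equation}\label{eq:mean}
\sup_{j\tau\le T\eps^{-2}}\ \sup_{k\in\Lambda}\Big|\E|\widehat u^j_k|^2-n(j\tau\eps^2,k)\Big|\le L^{-c}.
\end{equation}
Moreover a single realization is self-averaging. If $\phi$ is bounded and Lipschitz, then for $L$ large and every $j$ with $j\tau\le T\eps^{-2}$,
\begin{equation}\label{eq:lln}
\mathbb P\Big(\Big|\frac1N\sum_{k\in\Lambda}\phi(k)|\widehat u^j_k|^2-\int_{\R^d}\phi(k)n(j\tau\eps^2,k)\,dk\Big|>L^{-c}\Big)\le L^{-1}.
\end{equation}
\end{theorem}

\begin{remark}
Here $\tau K^2\to\infty$, and the scheme is neither filtered nor dealiased. The lower bound on $\gamma$ and the upper bound on $\kappa$ are limitations of the proof. No closeness between individual trajectories of \eqref{SS} and \eqref{NLS} is claimed.
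\end{remark}

From now on we set
\[
\delta=1-\gamma\in(0,\tfrac1{10}],\qquad w=(\eps N)^{-1}=L^{1-\delta-d},\qquad D=\lceil(\log L)^2\rceil .
\]
We take $\kappa_0/\delta$ so small that every power $K^C$ met below is much smaller than every power $L^{c\delta}$ met below.

\subsection{Picard iterates and graphs}

The letter $t\in[0,T]$ denotes kinetic time, and $j(t)=\lfloor t/(\tau\eps^2)\rfloor$. The nonlinear substep of \eqref{SS} is the flow of $i\partial_tu=\eps|u|^2u$, and $\mu=N^{-1}\sum|\widehat u_k^j|^2$ is conserved. Hence $\widehat u^j_k=e^{-i\tau j(|k|^2+2\eps\mu)}a_k(j\tau\eps^2)$, where
\begin{equation}\label{eq:a}
\partial_ta_k=\cN_k(t,a):=-iw\sum_{k_1-k_2+k_3=k}(1-\one_{k_1=k}-\one_{k_3=k})\,e^{-i\tau j(t)\Omega}\,a_{k_1}\overline{a_{k_2}}a_{k_3}.
\end{equation}
The sum is over $\Lambda$, and $\Omega=|k_1|^2-|k_2|^2+|k_3|^2-|k|^2$. We insert a coupling constant $z$ and a small source, and define the Picard iterates $U_n$ by the formal solution $\sum z^nU_n$ of
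\begin{equation}\label{eq:picard}
a(t)=\sqrt{n_0}\,g+\zeta\,\xi\,\one_{t>s_0}+z\int_{s<t}\cN(s,a(s))\,ds .
\end{equation}
Here $\xi$ is an independent copy of $g$, $s_0\in[0,T]$, and $\zeta\in[-1/L,1/L]$. The source will give access to the linearized flow.

Until the end of Section \ref{sec:rest}, times belong to the finite set $\eta\Z\cap[0,T]$ and integrals in time mean $\eta\sum$. The step $\eta$ divides $\tau\eps^2$ and satisfies $(\log L)^4\le\log(1/\eta)\le2(\log L)^4$. This auxiliary discretization is removed in Section \ref{sec:conv}. Let $F_{nm}=N^{-1}\sum_k\phi(k)U_{n,k}(t)\overline{U_{m,k}(t)}$, with $\phi$ real.

\begin{proposition}\label{prop:main}
There is a complex neighborhood $\cD$ of $[0,1]$, independent of $L$, such that the following holds uniformly in $t,k,s_0,\zeta$. The formal series
\[
\sum z_1^{n_1}z_2^{n_2}\,\E\big[U_{n_1,k}(t)\overline{U_{n_2,k}(t)}\big]
\qquad\text{and}\qquad
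\sum z_1^{n_1}\cdots z_4^{n_4}\,\big(\E[F_{n_1n_2}F_{n_3n_4}]-\E F_{n_1n_2}\E F_{n_3n_4}\big)
\]
agree up to total degree $4D$ with holomorphic functions $\Gamma$ on $\cD^2$ and $\Gamma'$ on $\cD^4$ such that
\[
|\Gamma|\lesssim1,\qquad|\Gamma(1,1)-n(t,k)|\lesssim L^{-c\delta},\qquad|\Gamma'|\preceq N^{-1}.
\]
\end{proposition}

We now describe these series by graphs. Each vertex has a time and four legs. Each leg has a wave number in $\Lambda$ and a label, made of a \emph{type} $\varphi$ or $\psi$, a \emph{replica} $\alpha\in\{1,\dots,4\}$ and a \emph{charge} $\pm$. The symbols $\varphi_\alpha^\pm$ stand for $\sum z_\alpha^nU_n$ and $\sum z_\alpha^n\overline{U_n}$.

At a vertex with time $s$, the legs have the same replica $\alpha$, charges $(+,-,+,-)$, and wave numbers with $k_1-k_2+k_3-k_4=0$. Exactly one leg has type $\psi$. If $\iota$ is its charge, the vertex has the value
\begin{equation}\label{eq:vertex}
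2i\iota z_\alpha w\,(1-\one_{k_1=k_4}-\one_{k_3=k_4})\,e^{-i\tau j(s)\Omega}.
\end{equation}
A line joins two legs with opposite charges and the same wave number. Its value is given by a kernel $G(k;t,t')$, which is a matrix in the labels. We call \emph{correlations} and \emph{responses} the entries
\[
\sC_{\alpha\beta}(k;t,t')=\jb{\varphi_\alpha^+(t)\varphi^-_\beta(t')},\qquad\sR^\pm_\alpha(k;t,t')=\jb{\varphi^\pm_\alpha(t)\psi_\alpha^\mp(t')}.
\]
A kernel is \emph{causal} if it is symmetric under exchange of its two ends, has no other entries, and $\sR=0$ for $t\le t'$. The free kernel $G_0$ is the causal kernel with $\sC=n_0(k)$ and $\sR=\one_{t>t'}$. Products of kernels are taken in labels and times, at fixed $k$. The source adds $G_0\Sigma_\zeta G_0$ to $G_0$, where $\Sigma_\zeta$ has only $\psi\psi$ entries, equal to $\zeta^2$ times the unit mass at $(s_0,s_0)$.

A moment of the fields $\varphi$ is the sum, over all graphs with the corresponding external legs, of the value of the graph divided by its number of automorphisms \cite{Wyld,MSR}. Indeed, the response line leaving a vertex leads to a strictly later time. The responses therefore form one Duhamel tree for each external leg, and the correlations are the Wick pairing of the leaves.

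\section{Counting and dispersive estimates}\label{sec:disp}

\subsection{Counting quartets}

A \emph{window} is a set $\nu+\frac{2\pi}\tau\Z+[-C\eps^2,C\eps^2]$. A subset of $\Lambda$ is \emph{sparse} if it has $\preceq L^{d-1/2}$ elements. A vector $q\in\Lambda$ is \emph{forward} if $|q|\le L^{2\delta-1}$; there are $O(L^{2d\delta})$ of them.

The legs of a quartet $k_1-k_2+k_3-k_4=0$ can be grouped in two ways into \emph{halves}, each made of two legs of opposite charges. The corresponding \emph{transfers} are $q_1=k_1-k_4$ and $q_2=k_3-k_4$. The quartet is \emph{admissible} if its transfers are both nonzero or both forward. It is \emph{ordinary} if they are both forward or both not forward.

\begin{lemma}\label{lem:count}
Let $W$ be a window.
\begin{enumerate}
\item[(a)] For $p\in\Lambda$, there are $\preceq L^{d-2+2\delta}$ values of $k$ with $|k|^2+|p-k|^2\in W$. For $q\ne0$, there are $\preceq L^{d-1+2\delta}=L^\delta w^{-1}$ values of $k$ with $|k+q|^2-|k|^2\in W$.
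\item[(b)] Given one leg, there are $\preceq w^{-2}$ admissible quartets with $\Omega\in W$. There are $\preceq L^{-2\delta}w^{-2}$ if a second leg is restricted to a sparse set.
\item[(c)] Given two legs, there are $\preceq L^{-\delta}w^{-1}$ ordinary quartets with $\Omega\in W$. There are $\preceq L^{-2\delta}w^{-1}$ unless the two legs form a half whose transfer lies in a fixed sparse set $\mathcal B$. This set contains no forward vector.
\end{enumerate}
\end{lemma}

\begin{proof}
There are $O(1)$ possible reductions modulo $K\Z^d$, and only $O(K^2)$ intervals of $W$ matter. We fix one of each. The first condition in (a) then says that the squared length of an integer vector lies in an interval of length $O(L^{2\delta})$. By the divisor bound, each value is taken $\preceq L^{d-2}$ times.

In the second condition, let $P\in\Z^d\setminus\{0\}$ be the relevant representative of $Lq$, and $P_0$ the primitive vector parallel to it. The integer $P_0\cdot Lk$ takes $O(1+L^{2\delta}|P_0|/|P|)$ values. Each is taken $\preceq L^{d-1}/|P_0|$ times, since the lattice $P_0^\perp\cap\Z^d$ has covolume $|P_0|$ and contains $d-1$ independent vectors of length $O(KL)$. The count is thus
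\begin{equation}\label{eq:mq}
\preceq L^{d-1}\big(|P_0|^{-1}+L^{2\delta}|P|^{-1}\big).
\end{equation}
This proves (a). For (b), we sum these bounds over the second leg, using
\[
\sum_{0<|P|\lesssim KL}|P_0|^{-1}\preceq L^{d-1},\qquad\sum_{P\in S}|P|^{-1}\lesssim|S|^{1-1/d},\qquad w^{-2}=L^{2d-2+2\delta}.
\]
The $O(L^{4d\delta})$ quartets with two forward transfers are harmless.

For (c), let $\mathcal B$ consist of the non-forward $q$ for which $|P_0|\le L^\delta$ or $|P|\le L^{3\delta}$ for some relevant representative. It has $\preceq L^{1+(d-1)\delta}+L^{3d\delta}$ elements. If the given transfer is not forward, we apply \eqref{eq:mq}. If it is forward, so is the other one, which leaves $O(L^{2d\delta})$ choices. Equal charges are covered by (a).
\end{proof}

Summing a geometric series gives, for every real $\nu$,
\begin{equation}\label{eq:time}
\Big|\int e^{-i\tau j(s)\Omega+i\nu s}ds\Big|\lesssim\Big(1+\eps^{-2}\operatorname{dist}\big(\Omega-\eps^2\nu,\tfrac{2\pi}\tau\Z\big)\Big)^{-1}\le\sum_lc_l\one_{\Omega\in W_l},\qquad\sum_lc_l\preceq1,
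\end{equation}
with windows $W_l$ that depend only on $\nu$. This suggests the norms
\[
\|X\|=\inf\sum_{\nu,\nu'}\sup_k|\widehat X(k;\nu,\nu')|,\qquad\|\Sigma\|_*=\sup_{k,\nu,\nu'}\Big|\iint\Sigma(k;s,s')e^{i\nu s+i\nu's'}ds\,ds'\Big|,
\]
where the infimum runs over all expansions $X=\sum\widehat X(k;\nu,\nu')e^{i\nu t+i\nu't'}$. The first norm is submultiplicative for pointwise products, and $\|X\Sigma Y\|\lesssim\|X\|\|\Sigma\|_*\|Y\|$.

On a cyclic grid of length about $3T$, a function of bounded variation has Fourier coefficients $O(\jb\nu^{-1})$, whose sum is $O(\log(1/\eta))$. So $\one_{t>t'}$ has norm $\preceq1$, and so does any function of $(k,t)$ that is bounded and Lipschitz in $t$ uniformly in $k$.

A \emph{melon} is a pair of vertices joined by three lines. Let $\Sigma(X_1,X_2,X_3)$ be $\frac16$ times its value with lines $X_i$, seen as a kernel in its two free legs, and let $\Sigma[G]=\Sigma(G,G,G)$. By \eqref{eq:time} and Lemma \ref{lem:count}(b),
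\begin{equation}\label{eq:melon}
\|\Sigma(X_1,X_2,X_3)\|_*\preceq\|X_1\|\|X_2\|\|X_3\|.
\end{equation}
Dropping the two indicators in \eqref{eq:vertex} changes the left side by at most $\preceq w^2N\prod\|X_i\|$, and $w^2N\le L^{-2\delta}$.

\subsection{Discrete dispersive estimates}

The \emph{lag} of a melon with times $s,s'$ is $r=j(s)-j(s')$. It is \emph{short} if $|r|\le r_1:=L^{2\delta}$ and \emph{long} otherwise. We define
\[
\sM^L_r(f_1,f_2,f_3)(k)=\frac1{N^2}\sum_{k_1-k_2+k_3=k}e^{-i\tau r\Omega}f_1(k_1)f_2(k_2)f_3(k_3),\qquad\|f\|_2^2=\frac1N\sum_{k\in\Lambda}|f(k)|^2 .
\]
A \emph{bump} is a function supported in a unit ball inside $\{|k|_\infty\le K/3\}$, with all derivatives $O(1)$.

\begin{lemma}\label{lem:disp}
Assume that two arguments of $\sM_r^L$ are bumps, and call $f$ the remaining one.
\begin{enumerate}
\item[(a)] For short lags, $\|\sM^L_r\|_2\lesssim\jb r^{-d}\|f\|_2$ and $\|\sM_r^L\|_\infty\lesssim\jb r^{-d/2}\|f\|_2$.
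\item[(b)] If $f=1$, then $\sum_{|r|\le r_1}\|\sM^L_r\|_\infty\lesssim1$.
\item[(c)] For any interval $I$ of long lags $|r|\lesssim\eps^{-2}$ and any real $\nu$, one has $\|\sum_{r\in I}e^{i\nu r}\sM_r^L\|_\infty\preceq L^{-\delta}\|f\|_\infty$. The factor $L^{-\delta}$ improves to $L^{-2\delta}$ if the bumps have opposite charges.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Up to unimodular factors, $f\mapsto\sM_r^L$ is a convolution on $\Lambda$. Its multiplier is the product of two free waves $N^{-1}\sum_kf_i(k)e^{\pm i(k\cdot x-\tau r|k|^2)}$. By Poisson summation and stationary phase, each is $O(\jb r^{-d/2})$ when $|r|\le r_1$. Both bounds follow from Plancherel's identity.

(b) If the bumps have opposite charges, we fix the difference $q$ of their wave numbers. The phase is then linear, and the inner normalized sum is $O(\jb{rq}^{-d-1})$. Summing over $q$ gives $O(\jb r^{-d})$.

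If the charges are equal, we write $k_{1,3}=p/2\pm y$, so that $\Omega=2|y|^2+\vartheta(p)$ with $\vartheta(p)=|p|^2/2-|k_2|^2-|k|^2$. Up to a negligible error, the normalized sum over $y$ is a smooth function of $p$ with all derivatives $O(\jb r^{-d/2})$. Its support meets $O(1)$ boxes on which $\vartheta$ is quadratic with Hessian $-\mathrm{Id}$. We compare the sum over $p$ with an integral and apply van der Corput's lemma in each coordinate. This gives $O(\jb r^{-d}+K\jb r/L)$, which is summable as required.

(c) Let $\omega=\tau/(\pi L^2)$ and $e(r)=L^{-1}\#\{h\in\Z:|h|\le4KL,\ \operatorname{dist}(\omega rh,\Z)\le K/L\}$. We claim that
\begin{equation}\label{eq:e}
\sum_{r_1<|r|\lesssim\eps^{-2}}e(r)^d\preceq L^{-2\delta}.
\end{equation}
Since $e\preceq1$, we may take $d=2$. The $h$ for which the nearest integer is $0$ contribute $\preceq1/L+1/|r|$ to $e(r)$, which is acceptable. It remains to count the $(r,h,l,h',l')$ with $ll'\ne0$ and $|\omega rh-l|,|\omega rh'-l'|\le K/L$. They satisfy $|l'|\preceq L^{1-2\delta}$ and $|lh'-l'h|\preceq1$. Given $(l',h)$, the divisor bound leaves $\preceq1$ pairs $(l,h')$, and then $\preceq1+L/|h|$ values of $r$. The total is $\preceq L^{2-2\delta}$, which proves \eqref{eq:e}.

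For opposite charges, Poisson summation shows that the inner sum in (b) is negligible unless each coordinate of $Lq$ is counted by $e(r)$. So $|\sM^L_r|\lesssim e(r)^d\|f\|_\infty$ up to a negligible term, and \eqref{eq:e} applies.

For equal charges, we separate $p$ and $y$ by a Fourier series and fix $Lp$ modulo $2$. We are left with
\[
\frac1N\sum_p\Big|\sum_{r\in I}W_re^{ir(\nu-\tau\vartheta(p))}\Big|,\qquad W_r=\frac1N\sum_y\chi(y)e^{-2i\tau r|y|^2},
\]
where $\chi$ is smooth with support of bounded diameter. Expanding the square produces linear phases, so $|W_r|^2\lesssim e(r)^d$ as above. As in Lemma \ref{lem:count}(a), an arc of length $\eps^2$ contains $\preceq\eps^2N$ of the points $\tau\vartheta(p)$ modulo $2\pi$. By Cauchy--Schwarz and the large sieve, the expression is $\preceq(\sum|W_r|^2)^{1/2}\preceq L^{-\delta}$.
\end{proof}

\section{Convergence of the leading graphs}\label{sec:lead}

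The sum of all graphs obtained from a line by repeated insertion of melons is the unique formal solution of
\begin{equation}\label{eq:dyson}
G=G_0+G_0(\Sigma[G]+\Sigma_\zeta)G .
\end{equation}
We solve this equation for $z\in\cD^4$ by a consistency and stability argument.

\subsection{The kinetic approximation}\label{sec:kin}

Let $\sM_r$ be defined as $\sM^L_r$, with the integral over $(a,b)\in\R^{2d}$ in place of the normalized sum. Poisson's formula gives $Q=2\tau\sum_{r\in\Z}\sM_r$. If two arguments are smooth and supported in unit balls and the third is $1$, stationary phase gives $|\sM_r|\lesssim\jb{\tau r}^{-d}$, uniformly in $k$ and in the balls. Since the measure defining $Q$ is positive, it gives mass $O(1)$ to any set where two of the $k_i$ lie in given unit balls. This bound is uniform for bounded $\tau$.

One of the $|k_i|$ is at least $|k|/3$. Hence the right side of \eqref{WKE} is a bounded cubic map for the norm $\|\jb k^{d+1}\cdot\|_\infty$, which gives local well-posedness. For a higher weight, the same argument gives a bound that is linear in the higher norm. So it does for derivatives, which act on the three factors by the Leibniz rule in the variables $(a,b)$ and are handled by interpolation. Solutions with Schwartz data therefore remain Schwartz on their lifespan. The integrating factor formula shows that $n\ge0$.

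For $z_\alpha\in[0,1]$, let $n_{\alpha\alpha}(t)=n(z_\alpha^2t)$ and
\begin{equation}\label{eq:sigma}
\sigma^\pm_\alpha=z_\alpha^2\tau\sideset{}{'}\sum_{r\ge0}\big(2\sM_{\pm r}(n_{\alpha\alpha},1,n_{\alpha\alpha})-4\sM_{\pm r}(1,n_{\alpha\alpha},n_{\alpha\alpha})\big),
\end{equation}
where the prime gives weight $\frac12$ to $r=0$. All derivatives of $\sigma_\alpha^\pm$ are bounded. The function $n_{\alpha\alpha}$ solves the case $\alpha=\beta$ of
\begin{equation}\label{eq:nab}
\partial_tn_{\alpha\beta}=\Phi_{\alpha\beta}+(\sigma_\alpha^++\sigma_\beta^-)n_{\alpha\beta},\qquad\Phi_{\alpha\beta}=z_\alpha z_\beta Q(n_{\alpha\beta},n_{\alpha\beta},n_{\alpha\beta}),\qquad n_{\alpha\beta}(0)=n_0 .
\end{equation}
For $\alpha\ne\beta$, we write \eqref{eq:nab} with an integrating factor. Since $\sigma^-_\alpha=\overline{\sigma^+_\alpha}$, Cauchy--Schwarz shows that the resulting integral map preserves the set $\{|f|\le\sqrt{n_{\alpha\alpha}n_{\beta\beta}}\}$. Thus $n_{\alpha\beta}$ exists on $[0,T]$. By analytic dependence on parameters and compactness, all these functions extend holomorphically to $z\in\cD^4$ for some neighborhood $\cD$ of $[0,1]$, with uniform bounds on their seminorms. \emph{All estimates below are uniform in $z\in\cD^4$.}

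We restrict these functions to $\Lambda$, with one change that accounts for aliasing. Fix a smooth cutoff $\chi(k/K)$ equal to $1$ for $|k|_\infty\le K/8$ and supported in $|k|_\infty<K/4$. The \emph{core} of a function is its product with this cutoff. For $|k|_\infty>K/4$ we redefine $\sigma_\alpha^\pm$ by \eqref{eq:sigma}, using $\sM^L$, only short lags, and the core of $n_{\alpha\alpha}$. By Lemma \ref{lem:disp}(b) and a partition of unity, $\sigma$ and $\partial_t\sigma$ remain $O(1)$.

Let $\Sl$ be the symmetric kernel supported on $t=t'$ that acts by multiplication, with $\psi\varphi$ entries $\sigma^\pm_\alpha$ and $\psi\psi$ entries $\Phi_{\alpha\beta}$. The solution of $\bG=G_0+G_0\Sl\bG$ is causal and explicit. With $\rho_\alpha^\pm(t)=\prod_{s<t}(1+\eta\sigma^\pm_\alpha(s))$,
\begin{equation}\label{eq:bar}
\begin{gathered}
\bar\sR^\pm_\alpha(t,t')=\one_{t>t'}\frac{\rho^\pm_\alpha(t)}{\rho^\pm_\alpha(t'+\eta)},\qquad
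\bar\sC_{\alpha\beta}(t,t')=\rho^+_\alpha(t)\rho_\beta^-(t')\Psi_{\alpha\beta}(\min(t,t')),\\
\Psi_{\alpha\beta}(t)=n_0+\int_{s<t}\frac{\Phi_{\alpha\beta}(s)}{(\rho_\alpha^+\rho^-_\beta)(s+\eta)}\,ds .
\end{gathered}
\end{equation}
The factors $\rho$, $1/\rho$ and $\Psi$ are bounded and Lipschitz in time, together with their $k$-derivatives on $|k|_\infty\le K/4$, and $\Psi$ decays rapidly in $k$. Hence $\|\bG\|\preceq1$, and $\bar\sC$ differs negligibly from its core. Also $\bar\sC_{\alpha\beta}(t,t)=n_{\alpha\beta}(t)$ up to a negligible error. After a partition of unity, Lemma \ref{lem:disp} applies to the core of $\bG$, either at fixed times or after Fourier expansion in time.

\subsection{Consistency}

\begin{lemma}\label{lem:cons}
Let $\sE=\Sigma[\bG]-\Sl+\Sigma_\zeta$. Then $\|\sE\|_*\preceq1$ and $\|\bG\sE\bG\|\preceq L^{-\delta}$. On $|k|_\infty\le K/16$ the last bound improves to $L^{-2\delta}$.
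\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:melon}. The source and the indicators in \eqref{eq:vertex} contribute $\preceq L^{-2\delta}$ in $\|\cdot\|_*$.

A nonzero melon has at least two correlations, so its long lags contribute $\preceq L^{-\delta}$ by Lemma \ref{lem:disp}(c). If $|k|_\infty\le K/16$, the decay of the correlations lets us replace the third line by its core too. We can then choose two smooth lines of opposite charges, and get $L^{-2\delta}$.

For short lags, we replace each line by its one-sided value at $(s,s)$, which is $n_{\alpha\beta}(s)$ or $1$. The error is $\preceq\eps^2r_1^2$ in $L^1(ds\,ds')$. The $\psi\psi$ entry becomes $\eps^{-2}m_{j(s)-j(s')}(s,k)$, where $m_r=0$ for long lags and $|m_r|+|\partial_sm_r|\preceq1$. The $\psi\varphi$ entry has the same form with a factor $\one_{s>s'}$. From \eqref{eq:vertex}, the coefficients are respectively
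\[
2z_\alpha z_\beta\sM^L_{\pm r}(n_{\alpha\beta},n_{\alpha\beta},n_{\alpha\beta})\quad\text{and}\quad z_\alpha^2\big(2\sM^L_{\pm r}(n_{\alpha\alpha},1,n_{\alpha\alpha})-4\sM^L_{\pm r}(1,n_{\alpha\alpha},n_{\alpha\alpha})\big).
\]
The corresponding entries of $\Sl$ are the multiplications by $\tau\sum_rm_r$ and $\tau\sum'_{r\ge0}m_r$, up to $O(1/r_1)$. For $|k|_\infty\le K/4$ this follows from Poisson summation. For larger $k$ it follows from the definition of $\sigma$ and the decay of $\Phi$.

Let $Y$ be the difference between one of these kernels and its local version. By \eqref{eq:bar}, the outer lines are sums of products of Lipschitz functions of one time and of step functions. We absorb the Lipschitz functions of $s$ and $s'$ into $m_r$, with the same error as above. Expanding the step functions, it remains to bound
\[
\sum_{\nu,\nu'}\jb\nu^{-1}\jb{\nu'}^{-1}\sup_k\Big|\iint Y(k;s,s')e^{i\nu s+i\nu's'}ds\,ds'\Big|.
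\]
If $|\nu|,|\nu'|\le L$, we replace $e^{i\nu's'}$ by $e^{i\nu's}$ and average over each time step. The two parts of $Y$ cancel, with an error $\preceq L\eps^2r_1^2=L^{6\delta-1}$.

For the other frequencies we bound the two parts separately. We fix $u=s-s'$. The lag then takes two values, on sets of $s$ that do not depend on $k$. So the Fourier coefficients in $s$ are bounded, uniformly in $k$, by $\eps^{-2}b_u$ with $\|b_u\|_{\ell^2}\preceq1$. By Cauchy--Schwarz,
\[
\sum_{\max(|\nu|,|\nu'|)>L}\jb\nu^{-1}\jb{\nu'}^{-1}b_u(\nu+\nu')\preceq L^{-1/2}.
\]
Integrating over $|u|\lesssim r_1\eps^2$ gives $L^{2\delta-1/2}$, and the local part is treated in the same way. Both errors are at most $L^{-2\delta}$.
\end{proof}

\subsection{Stability}

For a kernel $G$, define the \emph{ladder operator} $\cL_GX=3\,G\,\Sigma(G,G,X)\,G$, and let $\cL=\cL_{\bG}$. It acts on all kernels $X$, causal or not. Let $X_A$ be obtained by multiplying $X$ by $\jb k^{A}$ where its earlier end has type $\varphi$, and by $\jb k^{-A}$ where its earlier end has type $\psi$. At equal times the second end counts as the earlier one. Set $\|X\|_A=\|X_A\|$.

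\begin{lemma}\label{lem:stab}
There is $A_0=A_0(d)$ such that, for each fixed $A\ge A_0$, the operator $(1-\cL)^{-1}$ has norm $\preceq1$ for $\|\cdot\|_A$. It also has norm $\preceq1$ for $\|\cdot\|$.
\end{lemma}

\begin{proof}
The last claim follows from the case $A=A_0$. Let $s,s'$ be the times of the two vertices, and $t,t'$ those of the output. The terms with $s=s'$ carry a factor $\eta$ and are negligible.

\emph{Weights.} The earlier vertex has one leg of type $\psi$. There are three cases.
\begin{enumerate}
\item[(i)] This leg is the free one. The inner lines are two correlations and an entry of $X$ of size $\jb k^{-A}$. The melon then has size $\jb k^{-A}$.
\item[(ii)] It belongs to $X$, of size $\jb k^A$. The other inner lines are correlations, and the melon has size $\jb k^A$.
\item[(iii)] It belongs to a response. The other inner lines are a correlation and an entry of $X$ of size $\jb k^{-A}$. The melon is bounded.
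\end{enumerate}
These statements follow from conservation of wave numbers and Peetre's inequality, after localizing the lines to unit balls. For $A>d$ the sums over the balls converge, in weighted $\ell^2$ as well as in weighted $\ell^\infty$.

Suppose that the earlier end of the output, say $t'\le t$, has type $\varphi$, and that neither outer line is a correlation. Then $s'<t'$ and the free leg at $s'$ has type $\psi$. If $s<s'$, then $s<t$, so the free leg at $s$ has type $\psi$ too. In both situations we are in case (i). If an outer line is a correlation, it supplies the decay. So the weights cost no power of $K$ in what follows.

\emph{Small parts.} Let $\cL_1$ be the part of $\cL$ with $s\ne s'$, short lags, the cores of the two inner lines $\bG$, and no indicators in \eqref{eq:vertex}. The part of an inner correlation outside the core is negligible. An inner response occurs only in case (iii). If its wave number exceeds $K/8$, then the wave number of the output, of $X$ or of the inner correlation exceeds $K/24$. This gains $K^{-A}$ in \eqref{eq:melon}. The indicators and the long lags contribute $\preceq L^{-\delta}$, by Lemma \ref{lem:disp}(c) for the latter. Thus $\cL-\cL_1$ has norm $\preceq K^{-A}+L^{-\delta}$. If $A_0$ is large, it suffices to treat $\cL_1$.

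\emph{Volterra structure.} Let $x_\varphi(m)$ be the supremum of $\|X_A(\cdot\,;t,t')\|_2$ over $\max(t,t')=m$ and over the entries whose later end has type $\varphi$. Define $x_\psi$ likewise, and let $\tilde x_\varphi,\tilde x_\psi$ be the same quantities for $\cL_1X$.

If the later end of $X$ has type $\varphi$, the free leg of the later vertex has type $\psi$. The later end of the output then has type $\varphi$ and comes after $s$ and $s'$. If the later end of the output has type $\psi$, it comes before the vertex to which it is attached. By Lemma \ref{lem:disp}(a) and $\eps^{-2}\int\jb{j(s)-j(s')}^{-d}ds'\lesssim1$, we get
\[
\tilde x_\varphi(m)\lesssim\int_{m'<m}x_\varphi(m')\,dm'+\int x_\psi(m')\,dm',\qquad\tilde x_\psi(m)\lesssim\int_{m'>m}x_\psi(m')\,dm' .
\]
The constants do not depend on $L$ or $K$. Hence $\cL_1^p$ has norm at most $C^p/p!$ for $\sup_m(x_\varphi+x_\psi)$, and $(1-\cL_1)^{-1}$ is bounded for this norm.

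This norm is $\preceq\|X\|_A$. Conversely, the second bound in Lemma \ref{lem:disp}(a) and $\sum_{|r|\le r_1}\jb r^{-d/2}\preceq1$ control the melon in $L^1(ds\,ds')$ with values in weighted $\ell^\infty$. So $\|\cL_1X\|_A\preceq\sup(x_\varphi+x_\psi)$. The identity $(1-\cL_1)^{-1}=1+\cL_1(1-\cL_1)^{-1}$ concludes.
\end{proof}

\subsection{The sum of melons}

For a causal kernel and $q\in\Lambda$, define
\begin{equation}\label{eq:B}
\sB_q(k;t,t')=\sR^-_\alpha(k;t,t')\,\sC_{\alpha\alpha}(k+q;t,t')-\sC_{\alpha\alpha}(k;t',t)\,\sR_\alpha^+(k+q;t,t').
\end{equation}

\begin{proposition}\label{prop:G}
Equation \eqref{eq:dyson} has a causal solution $G$, holomorphic in $z\in\cD^4$, such that $\|G-\bG\|\preceq L^{-\delta}$ and $\|(1-\cL_G)^{-1}\|\preceq1$. For this kernel, $\|\sB_q\|\preceq L^{-2\delta}$ for all forward $q$.
\end{proposition}

\begin{proof}
Write $G=\bG+X$ and $\Pi=\Sigma[G]-\Sl+\Sigma_\zeta$. It suffices to solve $G=\sum_{m\ge0}(\bG\Pi)^m\bG$. For $\|X\|\le1$ we have $\|\Pi\|_*\preceq1$ and $\|\bG\Pi\bG\|\preceq L^{-\delta}+\|X\|$. In the term of order $m$ we use the second bound on every other factor $\Pi$. For $m=2$, in each term containing $X$ we use it on the other factor. The equation becomes
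\[
X=\varrho+\cL X+\mathcal Q(X),\qquad\varrho=\bG\sE\bG+\bG\sE\bG\sE\bG,
\]
where $\mathcal Q$ is holomorphic on $\|X\|\le L^{-\delta/2}$ and $\|\mathcal Q(X)\|\preceq(L^{-\delta}+\|X\|)^2$. By Lemmas \ref{lem:cons} and \ref{lem:stab} and Cauchy's estimate, $X\mapsto(1-\cL)^{-1}(\varrho+\mathcal Q(X))$ is a contraction of a ball of radius $K^CL^{-\delta}$. It preserves causal kernels and is holomorphic in $z$. This gives $G$. The bound on $(1-\cL_G)^{-1}$ follows from $\|\cL_G-\cL\|\preceq L^{-\delta}$.

For $\bG$ and $t>t'$, formula \eqref{eq:bar} shows that both terms of $\sB_0$ equal $\rho^+_\alpha(t)\rho^-_\alpha(t)\Psi_{\alpha\alpha}(t')$, up to factors $1+O(\eta)$. By smoothness of the core and decay of $\Psi$, we get $\|\sB_q\|\preceq|q|+\eta\le2L^{2\delta-1}$ up to a negligible term.

To pass to $G$, let $\varrho'$ consist of the response entries of $\varrho$ on $|k|_\infty>K/16$. On this set the correlation entries of $\varrho$ are $\preceq L^{-2}$, since each term contains $\bar\sC$ or a $\psi\psi$ entry of $\sE$. Hence $\|\varrho-\varrho'\|\preceq L^{-2\delta}$, and $X$ differs from $X'=(1-\cL)^{-1}\varrho'$ by $\preceq L^{-2\delta}$. For $A=\max(A_0,\delta/\kappa)$ we have $\|X'\|_A\preceq K^{-A}L^{-\delta}\le L^{-2\delta}$. In the terms of \eqref{eq:B} that are linear in $X'$, a response of $X'$ is multiplied by $\bar\sC$, which absorbs the weight. The quadratic terms are $\preceq L^{-2\delta}$.
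\end{proof}

\section{Convergence of the remaining graphs}\label{sec:rest}

\subsection{Ladders and forward vertices}

We join the external legs of replicas $1$ and $2$, and those of replicas $3$ and $4$ if present. Each joining point is called a \emph{cut}. The graphs in Proposition \ref{prop:main} are then the connected graphs with one or two cuts. We fix the wave number at the first cut and sum over all the others. A line through a cut is never counted in the definitions of melons and ladders.

\medskip\noindent\textbf{Melons.} Distinct melons have no common vertex. Replacing melons by lines as long as possible therefore leads to a unique graph. So it suffices to consider graphs without melons, with lines $G$ from Proposition \ref{prop:G}.

\medskip\noindent\textbf{Ladders.} A \emph{rung} is a pair of vertices joined by two lines. A \emph{ladder} of length $m$ is a sequence of disjoint rungs $(v_i,v_i')_{i\le m}$ with lines $v_iv_{i+1}$ and $v'_iv'_{i+1}$. It is \emph{long} if it is maximal and $m\ge3$. Each vertex of a long ladder lies on a single rung, so overlapping long ladders would extend each other. Long ladders are thus disjoint, and their lengths can be changed independently without affecting the rest of the graph.

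The two lines between consecutive rungs carry the same total charge and total signed wave number all along a ladder. The ladder is \emph{neutral} if both vanish. We split each long ladder into its neutral part and the rest, and sum the neutral part over $m\ge3$. Each rung has a symmetry factor $\frac12=3\cdot\frac16$, so this sum is the operator
\[
X\mapsto3\,\Sigma\big(G,G,\cL_G^2(1-\cL_G)^{-1}X\big),
\]
which is holomorphic on $\cD^4$. It has two pairs of legs, each with opposite charges, and with wave numbers $k$ and $k'$ respectively. Tested against an exponential in time on each leg, it gives a kernel $\ell(k,k')$ with
\begin{equation}\label{eq:link}
\sup_k\sum_{k'}|\ell(k,k')|+\sup_{k'}\sum_k|\ell(k,k')|\preceq1,\qquad\sup_{k,k'}|\ell(k,k')|\preceq L^{-1}.
\end{equation}
For the first bound, we take for $X$ an exponential times a unimodular function of $k'$, and use Proposition \ref{prop:G} and the symmetry between the two ends. For the second, we take $X$ supported at one $k'$. The first rung is then $\preceq w^2L^{d-1+2\delta}=L^{1-d}$ by Lemma \ref{lem:count}(a).

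The \emph{size} of a graph is the number of summed ladders plus the number of other vertices. We define $\Gamma$ and $\Gamma'$ by summing over graphs of size at most $4D$. They are holomorphic, and have the required Taylor coefficients because a graph of size $n$ vanishes to order at least $n$ at $z=0$.

\medskip\noindent\textbf{Forward vertices.} At each vertex outside the summed ladders we write
\[
1-\one_{q_1=0}-\one_{q_2=0}=(1-\one_{q_1\text{ forward}}-\one_{q_2\text{ forward}})+\one_{0\ne q_1\text{ forward}}+\one_{0\ne q_2\text{ forward}}.
\]
The first term is supported on ordinary quartets and defines an \emph{ordinary vertex}. The other two define \emph{forward vertices}, which come with a grouping into halves. The half with two legs $\varphi$ is the \emph{density half}, and the other is the \emph{response half}.

We fix all labels, with one exception. When both legs of a response half are joined by lines to both legs of a density half, we sum over the two positions of $\psi$. The sign $\iota$ in \eqref{eq:vertex} then turns the two lines into $\sB_q$. We call this configuration a \emph{cancelling bubble}.

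We now expand all lines and all $\sB_q$ in exponentials, integrate in time by \eqref{eq:time}, and take absolute values. For a graph of size $n$ this costs $K^{Cn}$. Each vertex is left with a weight $w$ and a condition $\Omega\in W$. Each cancelling bubble has an additional factor $L^{-2\delta}$.

\medskip\noindent\textbf{Links and components.} A rung of two ordinary vertices is \emph{neutral} if its four other legs form two pairs, each with one leg at each vertex, opposite charges and equal wave numbers. Summing over its inner wave numbers gives a kernel satisfying \eqref{eq:link}, by Lemma \ref{lem:count}(b) and (c). For each assignment of wave numbers we choose a maximal family of disjoint neutral rungs. There are at most $C^n$ possible families, and we fix one. Its rungs and the summed ladders are called \emph{links}. There is no neutral rung among the remaining ordinary vertices.

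Finally we split each link and each forward vertex into its two pairs of legs. In each pair we fuse the two lines into one edge, and place a \emph{mark} on it. Cuts are marks too. The graph falls into \emph{components}, each of which is a circle or a connected $4$-regular graph of ordinary vertices. At the mark of a forward vertex the wave number jumps by the transfer. It does not jump at other marks.

\subsection{Estimate of one component}

Let $H$ be a component with $p$ vertices and $m$ marks. Fix the jumps, and fix the wave number at one mark, called the \emph{entry}. Let $Z(H)$ be $w^p$ times the number of assignments on $H$ that satisfy the conditions above.

\begin{lemma}\label{lem:comp}
There is an absolute constant $c>0$ such that $Z(H)\le K^{Cp}L^{-\delta(cp-m)_+}$. If $p\ge1$ and $m\le2$, then also $Z(H)\le K^{Cp}L^{-2\delta}$.
\end{lemma}

\begin{proof}
We delete the edge of the entry, which leaves cycle rank $p$. We then repeat the following operations. First we delete all bridges, whose wave numbers are determined by conservation, and discard isolated vertices. Then, in a remaining connected piece, we remove a vertex of degree two if there is one (step A), and a vertex of degree three otherwise (step B). Such a vertex exists because $H$ is connected. We choose the wave numbers on its edges subject to its own window.

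Step A lowers the cycle rank by one and has $\preceq L^{-\delta}w^{-1}$ choices. Step B lowers it by two and has $\preceq w^{-2}$ choices. The powers of $w$ cancel, and each step A gains $L^{-\delta}$.

\emph{Rung steps.} Consider a step B at a vertex $v$. The piece stays connected, and its new bridges form a tree on its $2$-edge-connected blocks. We attach to this tree the three edges of $v$, as pendant edges. Since the piece had no bridge, these are the only leaves, so the tree is a tripod. Since the piece had no vertex of degree two, only the center of the tripod can be a block with no edge. For any step, let $\beta$ be the number of new pieces. If the center is a single vertex $v'$ and $\beta\le1$, then $v$ and $v'$ are joined by at least two edges. We call this a \emph{rung step}. Every step B with $\beta=0$ is a rung step.

Suppose that two of the edges $vv'$ are unmarked. They cancel in $\Omega_v+\Omega_{v'}$. What remains involves two known legs, the third unknown leg $x$ of $v$, and the third unknown leg $x'$ of $v'$. The signed sum of $k_x$ and $k_{x'}$ is known. It is nonzero if their charges are opposite, because the rung is not neutral. By Lemma \ref{lem:count}(a), $k_x$ lies in a sparse set, and the step gains $L^{-2\delta}$ by Lemma \ref{lem:count}(b). Any other rung step deletes a marked edge, so there are at most $m$ of those.

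\emph{Number of gains.} Let $p_3$ be the current number of vertices of degree three. Consider a step B which is not a rung step and leaves no vertex of degree two. It increases $p_3$ by $2\beta$ if the center has an edge, and by $2\beta-2$ otherwise. In both cases the increase is at least $2$. A step B that leaves a vertex of degree two is followed by a step A in that piece. So the number of all other steps is at most $2\#\mathrm A+\#\mathrm{rung}$, and each of them decreases $p_3$ by at most $2\beta+3$. Moreover $\sum(\beta-1)_+$ is at most the number of steps with $\beta=0$, hence at most $\#\mathrm A+\#\mathrm{rung}$. Since $p_3$ ends at zero, $p\le C(\#\mathrm A+\#\mathrm{rung})$. This proves the first bound.

\emph{The case $m\le2$.} If there are at least two steps A, we are done. If there is none, the last step removes three parallel edges. At least one is marked since there is no melon, and at most one since the entry was deleted. So this rung step gains $L^{-2\delta}$.

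Suppose that there is exactly one step A, at a vertex $x$. By Lemma \ref{lem:count}(c), we need only count the assignments for which the two known legs of $x$ form a half with transfer $q'\in\mathcal B$. Now $q'$ is the net flow out of $x$ through these two legs. It defines an integer linear form $\lambda$ on flows, which takes values in $\{0,\pm1\}$ on simple cycles and on simple paths between marks.

Assume first that $\lambda$ vanishes on the cycles that avoid the entry. It also vanishes on the flow that gives the same wave number to all lines, so it vanishes on all cycles. Then $q'$ is zero or, up to sign, the jump at the marks. It is forward, and so not in $\mathcal B$.

Otherwise there is a first step after which $\lambda$ vanishes on all remaining cycles. It precedes the removal of $x$, so it is a step B, at some vertex $v$. Just before it, $\lambda=\sum c_ix_i$, where $x_1+x_2+x_3=0$ are the flows on the edges of $v$. Any two of these edges lie on a simple cycle, so $c_i-c_j\in\{0,\pm1\}$. Hence $\lambda=\pm x_i$ for some $i$. The condition $q'\in\mathcal B$ restricts one leg of $v$ to a sparse set, and this step gains $L^{-2\delta}$.
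\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

Let $\mathcal H$ be the connected graph whose nodes are the components and whose edges are the links and the forward vertices. A \emph{cluster} is a maximal set of components connected by links. Let $f$ be the number of forward vertices and $s$ the number of edges of $\mathcal H$. Let $b$ be the cycle rank of the graph of clusters and forward vertices, and $b'$ the sum of the cycle ranks of the graphs of links within the clusters.

A component without a cut is \emph{good} if it is a cancelling bubble, or if $p\ge1$ and $m\le2$. Let $g$ be the number of good components. Each of them gains $L^{-2\delta}$. The jumps in a component add up to zero, so no component has exactly one forward mark. A component without a cut and with a single mark is good, since a circle of this kind would come from a melon.

\medskip\noindent\textbf{Step 1: summation along a tree.} We choose a spanning tree of links in each cluster, and complete these by forward vertices to a spanning tree of $\mathcal H$, rooted at the first cut. The transfers of the $b$ forward vertices outside the tree determine all the others. Each of these $b$ vertices thus costs $\lesssim wL^{2d\delta}\le L^{3\delta-1}$. Each link outside the tree costs $\preceq L^{-1}$.

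We then sum from the leaves to the root. Summing over the entry of a component costs $\preceq1$ across a link, by \eqref{eq:link}, and $\preceq L^\delta$ across a forward vertex, by Lemma \ref{lem:count}(a). We combine the gains of the good components and the first bound of Lemma \ref{lem:comp} with exponents $\frac34$ and $\frac14$. If $P$ is the total number of vertices in the components, the graph is bounded by
\begin{equation}\label{eq:total}
K^{Cn}\,L^{\delta f-\frac32\delta g-(1-2\delta)(b+b')-\frac\delta4(cP-2s-2)_+}.
\end{equation}

\medskip\noindent\textbf{Step 2: $f\le g+b'+6b$.} We may assume $f>0$. The graph of clusters has no bridge, since transfers are nonzero. Suppressing its nodes of degree two without a cut leaves at most $3b$ edges. Each of them is a path in the original graph of clusters.

A cluster without a cut contains a density half. Otherwise the leg $\psi$ of its latest vertex or half would have no later vertex to lead to. The term would then vanish as a formal series, and hence identically. Orient each forward vertex from its density half to its response half. No interior node of a path is a sink, so at most one is a source.

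Consider any other interior node. If it has no link, it is a cancelling bubble or has $p\ge1$, so it is good. If it has links, then either they contain a cycle, which is counted by $b'$, or they form a tree. In the last case both forward marks lie in the same component, so some leaf has a single mark and is good. A path has one more edge than interior nodes, and the claim follows.

\medskip\noindent\textbf{Step 3: $s\lesssim g+b+b'+1$.} A node of degree one in $\mathcal H$ is good or has a cut. Since $\mathcal H$ has cycle rank $b+b'$, the nodes of degree at least three have total degree $O(g+b+b'+1)$. A node of degree two is good, or has a cut, or has two forward marks, or is a circle between two links. No link lies between two circles of the last kind. Otherwise three consecutive links would lie in one neutral long ladder, which has been summed into a single link. With Step 2, this proves the claim.

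\medskip\noindent\textbf{Step 4: conclusion.} By Step 2 and $\delta\le\frac1{10}$, the exponent of $L$ in \eqref{eq:total} is at most
\[
-\tfrac\delta2(g+b+b')-\tfrac\delta4(cP-2s-2)_+ .
\]
By Step 3 and $n\le P+2s$, this is at most $-c\delta(n-C)_+$ for new absolute constants.

Assume now that there is one cut and that $n\ge1$. If $s=0$, Lemma \ref{lem:comp} gives a gain $L^{-2\delta}$. If $s\ge1$, then $\mathcal H$ has a cycle or a good leaf, so $g+b+b'\ge1$. After decreasing $c$, every such graph is therefore bounded by $(K^CL^{-c\delta})^n$.

There are at most $(Cn)^{Cn}$ graphs of size $n$, including all the choices made above, and $n\le4D\le K$. Thus $\Gamma=\sC_{12}(k;t,t)+O(L^{-c\delta/2})$, and $\sC_{12}(k;t,t)=n_{12}(t,k)+O(K^CL^{-\delta})$. The function $n_{12}$ is bounded, and equals $n$ at $z_1=z_2=1$.

With two cuts, the sum over graphs is $\preceq1$ for each wave number at the first cut. Hence $|\Gamma'|\preceq N^{-2}|\Lambda|\preceq N^{-1}$. \qed

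\section{Convergence of the scheme}\label{sec:conv}

We now prove Theorem \ref{thm}. Let $h$ map the unit disc conformally onto a thin ellipse in $\cD$ that contains $[0,1]$ and is symmetric about the real axis, with $h(0)=0$ and $h'(0)>0$. Its Taylor coefficients are real and bounded, and $h(y_0)=1$ for some $y_0\in(0,1)$. Define $V_n$ by the formal identity
\[
\sum_nh(y)^nU_n=\sum_ny^nV_n .
\]
We substitute $z_\alpha=h(y_\alpha)$ in Proposition \ref{prop:main} and apply Cauchy's inequalities on the unit polydisc. With $a^D=\sum_{n\le D}y_0^nV_n$, this gives, for $n\le D$,
\begin{equation}\label{eq:V}
\E|V_{n,k}(t)|^2\lesssim1,\qquad\big|\E|a^D_k(t)|^2-n(t,k)\big|\lesssim L^{-c\delta},\qquad\operatorname{Var}\Big(\frac1N\sum_k\phi(k)|a_k^D(t)|^2\Big)\preceq\frac1N .
\end{equation}

We return to continuous time. For $n\le D$, $V_n$ is a combination of iterated integrals of functions that are constant on each time step. Replacing these by Riemann sums of mesh $\eta$, and moving $t$ and $s_0$ by $O(\eta)$ while keeping their order, changes $V_n$ by $O(\eta L^{CD})$ in $L^4(\mathbb P)$. This is negligible, so \eqref{eq:V} holds for the true iterates of \eqref{eq:picard}.

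\medskip\noindent\textbf{Pathwise bounds.} For $t>s_0$, write $\partial_\zeta V_n(t)|_{\zeta=0}=J_n(t,s_0)\xi$, where $J_n$ is a real linear map of $\mathbb C^\Lambda$ that depends on $g$. Since $V_n$ is a polynomial of degree at most $2n+1$ in $\zeta\in[-1/L,1/L]$, Bernstein's inequality and \eqref{eq:V} give $\E\|J_n(t,s_0)\|_{\rm HS}^2\le L^C$.

From now on $\zeta=0$. On each time step, $V_n$ and $J_n(\cdot,s_0)$ are polynomials in $t$ of degree at most $n$. Interpolation at Chebyshev nodes bounds their suprema in $t$ by their values at $O(D\eps^{-2})$ points. Let $M=\exp((\log L)^{3/2})$. By Markov's inequality, outside an event $\mathcal E$ of probability at most $1/M$,
\[
\sup_t|V_n(t)|+\int_0^T\sup_{t>s}\|J_n(t,s)\|\,ds\le M\qquad\text{for all }n\le D .
\]

\medskip\noindent\textbf{Comparison with the numerical solution.} The series $V=\sum y^nV_n$ and $J=\sum y^nJ_n$ satisfy formally $\partial_tV=h(y)\cN(V)$ and $\partial_tJ=h(y)\cN'(V)J$. Let $J^D=\sum_{n\le D}y_0^nJ_n$. Since $h(y_0)=1$,
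\[
\partial_ta^D=\cN(a^D)+e,\qquad\partial_tJ^D=\cN'(a^D)J^D+e',\qquad a^D(0)=a(0),\qquad J^D(s,s)=\mathrm{Id},
\]
where $e$ and $e'$ contain only terms of degree larger than $D$ in $y_0$. Outside $\mathcal E$, both $\sup_t|e|$ and $\sup_t\int_0^t\|e'(t,s)\|ds$ are at most $M^Cy_0^D\le\exp(-c_1(\log L)^2)$, for some $c_1>0$ independent of $L$.

Let $\mathcal J(t,s)$ be the exact propagator of $\cN'(a^D)$. Duhamel's formula reads
\[
\mathcal J(t,s)=J^D(t,s)-\int_s^t\mathcal J(t,s')e'(s',s)\,ds' .
\]
Integrating in $s$ and absorbing the last term gives $\int_0^t\|\mathcal J(t,s)\|ds\lesssim M$. If $a$ solves \eqref{eq:a}, the difference $v=a-a^D$ therefore satisfies
\[
|v(t)|\le M^C\sup_{s\le t}\big(|e(s)|+|v(s)|^2+|v(s)|^3\big).
\]
By continuity in $t$, outside $\mathcal E$,
\begin{equation}\label{eq:path}
\sup_{t\le T}|a(t)-a^D(t)|\le\exp\big(-\tfrac{c_1}2(\log L)^2\big).
\end{equation}

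\medskip\noindent\textbf{The exceptional event.} By conservation of mass, $\E|a_k|^2\one_{\mathcal E}\le L^CM^{-1/2}$. Choose $p>2$ with $(p-1)y_0<1$. As $V_n$ is a Gaussian polynomial of degree at most $2n+1$, hypercontractivity \cite{Jan} gives $\|V_{n,k}\|_{L^p}\lesssim(p-1)^n\|V_{n,k}\|_{L^2}$. So $a^D_k$ is bounded in $L^p$, and $\E|a^D_k|^2\one_{\mathcal E}$ is negligible by H\"older's inequality.

Now \eqref{eq:mean} follows from \eqref{eq:V} and \eqref{eq:path}. For \eqref{eq:lln}, we apply Chebyshev's inequality to $N^{-1}\sum\phi|a_k^D|^2$, whose mean is $\int\phi\,n+O(K^dL^{-c\delta})$, and use \eqref{eq:path} again. \qed

\begin{remark}
The function $a^D$ is a deterministic linear combination of $U_0,\dots,U_D$. By \eqref{eq:path}, the Picard iterates of the scheme, suitably reweighted, approximate it on the whole kinetic lifespan.
\end{remark}

\section{Application to wave turbulence}\label{sec:appl}

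The Lie and Strang splittings have orders one and two on trajectories. For the spectrum on the kinetic time scale, both have infinite order.

\begin{corollary}\label{cor}
Let $d,\gamma,\kappa,n_0$ be as in Theorem \ref{thm}, and assume that the solution $n^*$ of the usual wave kinetic equation with data $n_0$ has lifespan larger than $T$. There is $\tau_0>0$ such that, for every $B>0$, every fixed $\tau\le\tau_0$ and $L$ large enough,
\[
\sup_{j\tau\le T\eps^{-2}}\ \sup_{k\in\Lambda}\Big|\E|\widehat u^j_k|^2-n^*(j\tau\eps^2,k)\Big|\le C_B\,\tau^B+L^{-c},
\]
where $C_B$ does not depend on $\tau$ or $L$.
\end{corollary}

\begin{proof}
The bounds of Section \ref{sec:kin} are uniform for $\tau\le1$. By positivity they also hold for the term $m=0$ alone, so $n^*$ is Schwartz. On the support of the terms with $m\ne0$ we have $|\Omega|\ge2\pi/\tau$. Hence, among any three of the four wave numbers, one has length $\gtrsim\tau^{-1/2}$. Thus $n^*$ solves \eqref{WKE} up to an error $O(\tau^B)$ in the norm $\|\jb k^{d+1}\cdot\|_\infty$. By Gronwall's lemma, for small $\tau$ the solution $n$ exists beyond $T$ and $n-n^*=O(\tau^B)$ on $[0,T]$. Theorem \ref{thm} concludes.
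\end{proof}

For $d\ge3$, \textsc{Deng} and \textsc{Hani} \cite[Theorem 1.1]{DH3} prove that the spectrum of the exact solution of \eqref{NLS} is $n^*+O(L^{-\theta})$ for some $\theta>0$, uniformly on the same time interval. The expectation is taken on the event, of overwhelming probability, that this solution is smooth. Their normalization differs from ours by a complex conjugation and by constant rescalings of space, time and amplitude. In these dimensions, Corollary \ref{cor} is therefore also a weak error estimate: the numerical and exact spectra differ by $O(\tau^B+L^{-\min(c,\theta)})$.

The additional resonances do matter for large steps. Assume that $n_0$ is positive exactly on the ball $|k|<R$, and that $\pi/(4R^2)<\tau<\pi/(2R^2)$. Choose a vector $x$ with $|x|^2=\pi/(4\tau)$, and take $k_1=k_3=x$, $k_2=-x$ and $k=3x$. This is a regular point of the surface $\Omega=-2\pi/\tau$, with $|x|<R$ and $|k|>2R$. It follows that $\partial_tn(0,k)>0$. On the other hand $\partial_tn^*(0,k)=0$, since $\Omega=0$ forces $|k|^2\le2R^2$. The scheme then sends wave action to high wave numbers at a positive initial rate, where the usual kinetic equation has none, and this effect does not disappear as $L\to\infty$.

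\end{document}
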